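\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\adw}{\operatorname{adw}}
\newcommand{\subw}{\operatorname{subw}}
\newcommand{\fhw}{\operatorname{fhw}}
\newcommand{\hw}{\operatorname{hw}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
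\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lead}[1]{\smallskip\noindent\textbf{#1}}
\setlist{itemsep=1pt,topsep=3pt}

\title{\bf Approximate Counting for Conjunctive Queries\\ is Tractable up to Bounded Submodular Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arenas, Croquevielle, Jayaram and Riveros (STOC 2021) gave a fully polynomial-time randomized approximation scheme (FPRAS) for counting the answers to conjunctive queries of bounded hypertree width. Focke, Goldberg, Roth and \v{Z}ivn\'y (PODS 2022) extended it to bounded fractional hypertree width, and asked whether it extends to bounded adaptive width, which is the same as bounded submodular width. For these classes, even deciding in polynomial time whether a query has an answer has been open since the work of Marx (JACM 2013).

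We answer both questions positively. Every class of conjunctive queries of bounded submodular width admits an FPRAS, a fully polynomial-time almost uniform sampler, and a deterministic polynomial-time decision algorithm. Together with a hardness theorem of Lanzinger, this completes the classification for arbitrary arity: the queries over a recursively enumerable class of hypergraphs admit an FPRAS if, and only if, the class has bounded submodular width, unless $k$-Clique has a randomized fixed-parameter algorithm.

The main step is a deterministic compilation theorem. The answers to a query $Q$ of adaptive width at most $w$ over a database $D$ can be compiled into a DNNF circuit in time $(\|Q\|+\|D\|)^{O(w\log^2 w)}$. We also obtain consequences for unions of queries, constraint satisfaction, factorized representations and probabilistic databases.
\end{abstract}

\newpage
\tableofcontents
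\newpage

%======================================================================
\section{Introduction}\label{sec:intro}

A conjunctive query (CQ) $Q(\bar x)\leftarrow R_1(\bar u_1),\ldots,R_n(\bar u_n)$ asks for the values of the output variables $\bar x$ that can be extended to all variables so that each atom becomes a fact of a database $D$. We write $Q(D)$ for the set of these answers. Three basic tasks are to decide whether $Q(D)$ is empty, to count it, and to sample from it. When both $Q$ and $D$ are part of the input, the first task is NP-complete \cite{CM77}, and exact counting is \#P-hard already for acyclic queries \cite{PS13}. One therefore looks for conditions on the hypergraph of $Q$ under which decision and approximate counting take polynomial time.

Arenas, Croquevielle, Jayaram and Riveros \cite{ACJR21} proved that bounded \emph{hypertree width} \cite{GLS02} is enough for a fully polynomial-time randomized approximation scheme (FPRAS) and a fully polynomial-time almost uniform sampler (FPAUS). Focke, Goldberg, Roth and \v{Z}ivn\'y \cite{FGRZ22} weakened the condition for an FPRAS to bounded \emph{fractional hypertree width}. This is also the most general width condition known to put the decision problem in polynomial time \cite{GM14,Lan26}.

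Two further measures, \emph{adaptive width} and \emph{submodular width}, were introduced by Marx \cite{Mar11,Mar13}. They satisfy
\[
\adw\ \le\ \subw\ \le\ \fhw\ \le\ \hw .
\]
The first two are bounded on the same classes \cite{Mar13}, and some of these classes have unbounded fractional hypertree width \cite{Mar11}. For bounded submodular width there are algorithms for decision \cite{Mar13} and approximate counting \cite{FGRZ22} that are polynomial in $D$ but at least exponential in $Q$. Marx left open whether decision takes polynomial time, and Focke et al.\ asked whether there is an FPRAS. The best general bound so far is the quasi-polynomial decision algorithm of Lanzinger \cite{Lan26}. We settle both questions.

\begin{theorem}[Theorem~\ref{thm:main}, informal]
Let $\cC$ be a class of CQs of bounded adaptive width, or equivalently of bounded submodular width. Given $Q\in\cC$ and a database $D$, there is an FPRAS for $|Q(D)|$ and an FPAUS for $Q(D)$, and emptiness of $Q(D)$ can be decided in deterministic polynomial time.
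\end{theorem}

The running times are polynomial in the query as well as in the database, and no decomposition has to be supplied. The result extends to unions of such queries (Proposition~\ref{prop:union}). No weaker condition on the hypergraph can be expected to suffice, because unbounded submodular width makes the decision problem W[1]-hard \cite{Lan26}.

\begin{corollary}[Corollary~\ref{cor:char}, informal]
Assume that $k$-Clique has no randomized fixed-parameter algorithm, and let $\cH$ be a recursively enumerable class of hypergraphs. The CQs whose hypergraph is in $\cH$ admit an FPRAS if, and only if, $\cH$ has bounded submodular width. The same holds for an FPAUS and for polynomial-time decision.
\end{corollary}

The characterization in \cite{ACJR21} is for classes of graphs, and rests on the lower bound of \cite{GSS01}. The corollary is its counterpart for hypergraphs of arbitrary arity.

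\lead{Compilation into circuits.}
The algorithms of \cite{ACJR21,FGRZ22} turn one tree decomposition of $Q$ into a tree automaton. This route is closed to us, since in general no single decomposition has small bags for all solutions. We use circuits in decomposable negation normal form (DNNF), in which different solutions may follow different decompositions. Meel and de Colnet \cite{MdC26} gave an FPRAS for counting the models of such circuits. Our contribution is to show that the circuit can be made polynomial.

\begin{theorem}[Theorem~\ref{thm:compile}, informal]
Given a CQ $Q$ of adaptive width at most $w\ge2$ and a database $D$, a DNNF circuit for $Q(D)$ can be built deterministically in time $(\|Q\|+\|D\|)^{O(w\log^2w)}$.
\end{theorem}

\subsection{Technical Overview}

Let $N$ bound the numbers of variables, atoms and facts, and treat $w$ as a constant. Call an assignment of all variables that satisfies all atoms a \emph{solution}.

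\lead{Regions and boundaries.}
A tree decomposition is a recursive process: take a connected region $R$, remove a separator, and continue in each component. Dynamic programming has to remember only $R$ and the values on its boundary. We allow each solution $\alpha$ to choose its own separators. The goal is a list of polynomially many pairs (region, boundary values) that serves all solutions.

\lead{Cuts that are cheap for one solution.}
Bounded adaptive width gives fractional balanced separators of constant weight. Such a separator places the hypergraph along the interval $[0,1]$, and each threshold $r$ defines a cut $S(r)$. The fractional edge cover number of $S(r)$ can be logarithmic \cite{KLSSX24}, so there can be quasi-polynomially many assignments on it. However, we construct a code under which, for each fixed $\alpha$ and most $r$, the values of $\alpha$ on $S(r)$ take only $O(\log N)$ bits.

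\lead{A hierarchy fixed in advance.}
The recursion has depth $O(\log N)$. If each fractional separator depended on the earlier thresholds, a region would need $O(\log^2N)$ bits to describe. We instead compute a binary tree of fractional separators from the hypergraph alone. Each of them is balanced for the weights of all its ancestors, so the weight of an old separator near the current region decays geometrically. Only the thresholds depend on $\alpha$.

\lead{Keeping old cuts apart.}
Many old cuts may still border the same region. We spread the description cost of each cut over the hyperedges, and call the total near the current region its \emph{load}. A new threshold is chosen so that short intervals around it carry little load. After a constant number of further levels, the surroundings of a region project onto a very short interval. If the new cut still reaches the region, that interval lies next to the threshold, so at most half of the older load is left there. The load therefore stays $O(\log N)$ at every depth.

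\lead{Describing a region.}
The load must also pay for the thresholds. A region depends on many bits of $r$ only if a connected set comes very close to $r$ without meeting the cut. Such a set has to pass through every intermediate scale, and each scale contributes a constant to the load. In total, a region and its boundary values are described by $O(\log N)$ bits. The algorithm lists all descriptions of that length.

\subsection{Other applications}

In Section~\ref{sec:apps} we show that constraint satisfaction problems of bounded submodular width are solvable in polynomial time, and that their projected solutions can be listed with polynomial delay. We prove, with no complexity assumption, that a class of join queries has factorized representations of polynomial size exactly when its submodular width is bounded. We also extend the FPRAS of van Bremen and Meel \cite{vBM23} for probabilistic databases from bounded hypertree width to bounded submodular width.

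\subsection{Related work}

The closest work on the structural side is by Lanzinger \cite{Lan26}. He proves that $\fhw=O(w\log w\cdot\log|V|)$ for a hypergraph with vertex set $V$ and adaptive width $w\ge 2$, which gives his quasi-polynomial algorithm. He reaches polynomial time for bounded incidence degeneracy and for bounded independence number, by showing that fractional hypertree width is then bounded. Our theorem covers the classes where it is unbounded. Marx \cite{Mar13} proved hardness for unbounded submodular width under the Exponential Time Hypothesis. Following the recently announced refutations of that hypothesis, Lanzinger proved the W[1]-hardness that we use.

Another line of work optimizes the exponent of $\|D\|$ and treats the query as fixed \cite{ANS17,AC26a,AC26b}. In that setting, circuits whose exponent is close to $\subw(Q)$ are known \cite{Mar13,BS19}, and their use for approximate counting is noted in \cite{BV25}. The hidden factor is superpolynomial in $Q$. We accept a larger exponent and remove this factor.

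Several of our tools are borrowed. The linear program for fractional balanced separators in hypergraphs is due to Korchemna et al.\ \cite{KLSSX24}, the minimax argument bounding its value by adaptive width is due to Lanzinger \cite{Lan26}, and region growing is due to Leighton and Rao \cite{LR99}. Section~\ref{sec:cuts} combines these three. Cutting at a random threshold, after grouping vertices by scale and offset so that a chain rule applies, follows Marx's rounding for submodular costs \cite{Mar13}. Our code is an explicit, solution-by-solution version of it. Sub-probability measures are used for query evaluation in \cite{ANS25}, and choosing separators that split the old boundary goes back to Robertson and Seymour \cite{RS95}. The new ingredients are the fixed hierarchy, the rule for choosing thresholds, and the short descriptions of regions.

Our circuits are not deterministic, so they do not give exact counts. Also, the hardness direction concerns classes defined by their hypergraphs. Arbitrary classes of queries raise separate questions \cite{BZ20}, which we do not address.

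%======================================================================
\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm and $\ln$ for the natural one.

\subsection{Hypergraphs, widths and queries}

\paragraph{Hypergraphs.}
In a hypergraph $H=(V,E)$, edges are nonempty subsets of $V$, and parallel edges are allowed. Every vertex $v$ lies in some edge. We fix one such edge $e(v)$ and call it the \emph{home} of $v$. Two distinct vertices are \emph{adjacent} if they share an edge. Paths, connected sets and components refer to this adjacency relation. The \emph{boundary} $\partial X$ of $X\subseteq V$ is the set of vertices outside $X$ that are adjacent to a vertex of $X$.

A \emph{weighting} is a function $y:E\to\mathbb{R}_{\ge0}$. For $F\subseteq E$ and $X\subseteq V$ we write
\[
y(F)=\sum_{e\in F}y(e),\qquad \|y\|=y(E),\qquad y[X]=\sum_{e\,:\,e\cap X\ne\emptyset}y(e),\qquad y[v]=y[\{v\}].
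\]
The weighting $y|X$ agrees with $y$ on the edges meeting $X$ and is zero elsewhere. An edge contains at most two vertices of an induced path. Hence
\begin{equation}\label{eq:path}
\sum_{v\in P}y[v]\le 2\,y[X]\qquad\text{for every induced path $P$ inside $X$.}
\end{equation}

\paragraph{Adaptive width.}
A \emph{tree decomposition} of $H$ is a tree whose nodes carry subsets of $V$, called bags, such that every edge lies in some bag and the nodes whose bags contain a given vertex form a subtree. A \emph{fractional independent set} is a function $\mu:V\to\mathbb{R}_{\ge0}$ with $\sum_{v\in e}\mu(v)\le1$ for every edge $e$. The \emph{adaptive width} $\adw(H)$ is the least $w$ such that, for every such $\mu$, some tree decomposition has $\sum_{v\in B}\mu(v)\le w$ for all its bags $B$. Submodular width is defined in the same way, with $\mu$ replaced by a monotone submodular set function that is $0$ on $\emptyset$ and at most $1$ on edges. Marx \cite{Mar13} proved that $\adw(H)\le\subw(H)\le O(\adw(H)^4)$. Our algorithms use only adaptive width.

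\paragraph{Conjunctive queries.}
Let $Q$ be a CQ and $D$ a database, with encoding lengths $\|Q\|$ and $\|D\|$. Atoms may contain constants and repeated variables. Atoms with no variables can be checked directly, so we assume that there are none. The hypergraph of $Q$ has the variables as vertices and, for each atom, an edge consisting of its variables. The widths of $Q$ are those of its hypergraph.

The \emph{table} $T_e$ of an edge $e$ is the set of assignments on $e$ that turn its atom into a fact of $D$. An assignment \emph{satisfies} $e$ if its restriction to $e$ is in $T_e$. A \emph{solution} is an assignment on $V$ that satisfies every edge, and $Q(D)$ is the set of restrictions of solutions to the output variables. Let $\dom(v)$ be the set of values that $v$ takes in some table. All assignments below map $v$ into $\dom(v)$.

Throughout, $N$ is the least power of two that is at least $4$, $|V|$, $|E|$ and every $|T_e|$. Thus $N=O(\|Q\|+\|D\|)$ and $|\dom(v)|\le N^2$. After renaming values in polynomial time, the tables have total size $N^{O(1)}$.

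\subsection{Approximate counting, sampling and DNNF circuits}

An \emph{FPRAS} for the size of a set $Z$ returns a number in $(1\pm\eps)|Z|$ with probability at least $1-\delta$, in time polynomial in the input size, $1/\eps$ and $\log(1/\delta)$. An \emph{FPTRAS} may take an additional factor that depends only on the query. An \emph{FPAUS} returns an element of $Z$ or $\bot$, returns each element with probability in $(1\pm\delta)/|Z|$, and runs in time polynomial in the input size and $\log(1/\delta)$.

A \emph{DNNF circuit} is a circuit of $\wedge$-gates and $\vee$-gates over literals and constants, in which distinct inputs of a $\wedge$-gate mention disjoint sets of variables. Its satisfiability is decided by one bottom-up pass \cite{Dar01}. We use the following result as a black box.

\begin{theorem}[Meel and de Colnet \cite{MdC26}]\label{thm:dnnf}
There is an FPRAS for the number of satisfying assignments of a given DNNF circuit.
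\end{theorem}

Fixing a variable in a DNNF circuit gives a DNNF circuit that is no larger. The problem is thus self-reducible, and the reduction from sampling to counting of Jerrum, Valiant and Vazirani \cite{JVV86} turns this FPRAS into an FPAUS.

To encode answers, take a Boolean variable $X_{v,a}$ for each output variable $v$ and each $a\in\dom(v)$, and put
\[
\langle v,a\rangle\ =\ X_{v,a}\wedge\bigwedge_{b\in\dom(v)\setminus\{a\}}\neg X_{v,b}.
\]
A circuit \emph{represents} $Q(D)$ if it is equivalent to $\bigvee_{\tau\in Q(D)}\bigwedge_v\langle v,\tau(v)\rangle$. Its satisfying assignments then correspond one-to-one to the answers.

%======================================================================
\section{From Conjunctive Queries to DNNF Circuits}\label{sec:reduction}

For an integer $w\ge2$, we study the following problem.
\begin{center}
\framebox{\begin{tabular}{ll}
\textbf{Problem:} & $\#w$-AW\\
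\textbf{Input:} & A conjunctive query $Q$ with $\adw(Q)\le w$ and a database $D$\\
\textbf{Output:} & $|Q(D)|$
\end{tabular}}
\end{center}

\begin{theorem}\label{thm:main}
For every $w\ge2$, the problem $\#w$-{\rm AW} admits an FPRAS and an FPAUS, and emptiness of $Q(D)$ is decidable in deterministic polynomial time. In all three algorithms, the dependence of the running time on $Q$ and $D$ is $(\|Q\|+\|D\|)^{O(w\log^2w)}$.
\end{theorem}

By Theorem~\ref{thm:dnnf} and the remarks around it, this follows at once from the next statement.

\begin{theorem}\label{thm:compile}
There is a deterministic algorithm that, given $w\ge2$, a CQ $Q$ with $\adw(Q)\le w$ and a database $D$, builds a DNNF circuit representing $Q(D)$ in time $(\|Q\|+\|D\|)^{O(w\log^2w)}$.
\end{theorem}

We first derive the characterization announced in the introduction.

\begin{corollary}\label{cor:char}
Assume that $k$-Clique has no bounded-error randomized fixed-parameter algorithm. Let $\cH$ be a recursively enumerable class of hypergraphs, and let the input be a CQ $Q$ whose hypergraph is in $\cH$, together with a database $D$. The following are equivalent:
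\begin{enumerate}
\item $|Q(D)|$ admits an FPRAS;
\item $|Q(D)|$ admits an FPTRAS;
\item $Q(D)$ admits an FPAUS;
\item emptiness of $Q(D)$ is decidable in polynomial time;
\item $\cH$ has bounded submodular width.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $\adw\le\subw$, Theorem~\ref{thm:main} shows that (5) implies the other four statements. For the converse we use a theorem of Lanzinger \cite{Lan26}: if $\cH$ is recursively enumerable and has unbounded submodular width, then deciding $Q(D)\neq\emptyset$ for queries with hypergraph in $\cH$ is W[1]-hard, parameterized by the size of the hypergraph. By intersecting the tables of parallel edges, we may assume that $\|Q\|$ is bounded by a function of that parameter. Each of (1)--(4) then gives a bounded-error fixed-parameter algorithm for this problem, and hence for $k$-Clique.
\end{proof}

\paragraph{Catalogues.}
A \emph{state} is a pair $(R,\gamma)$, where $R\subseteq V$ is nonempty and connected and $\gamma$ is an assignment on $\partial R$. A \emph{move} is an assignment on some subset of $V$.

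\begin{definition}\label{def:cat}
A \emph{catalogue} consists of a set $\cF$ of states and a set $\cM$ of moves. It \emph{covers} a solution $\alpha$ if there is a family $\cR$ of nonempty connected sets such that:
\begin{enumerate}[label=(\roman*)]
\item every component of $V$ is in $\cR$;
\item $(R,\alpha|_{\partial R})\in\cF$ for every $R\in\cR$;
\item for every $R\in\cR$ there is a set $S$ meeting $R$ such that $\alpha|_S\in\cM$ and every component of $R\setminus S$ is in $\cR$.
\end{enumerate}
\end{definition}

The next theorem is proved in Section~\ref{sec:catalogue}.

\begin{theorem}\label{thm:cat}
Given $w\ge2$, a hypergraph with $\adw(H)\le w$ and its tables, a catalogue that covers every solution can be computed deterministically in time $N^{O(w\log^2w)}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:compile}]
Compute the catalogue $(\cF,\cM)$ of Theorem~\ref{thm:cat}. Let $(R,\gamma)\in\cF$, let $\beta\in\cM$ have domain $S$, and put $\gamma'=\gamma\cup\beta|_{S\cap R}$. Call $\beta$ \emph{applicable} to $(R,\gamma)$ if $S$ meets $R$ and
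\begin{enumerate}[label=(\alph*)]
\item $\gamma'$ satisfies every edge that meets $R$ but not $R\setminus S$;
\item $(R',\gamma'|_{\partial R'})\in\cF$ for every component $R'$ of $R\setminus S$.
\end{enumerate}
These conditions make sense because the edges in (a) and the sets $\partial R'$ lie in $\partial R\cup(S\cap R)$. By induction on $|R|$, define $A(R,\gamma)$ as the set of assignments on $R$ of the form
\[
\beta|_{S\cap R}\ \cup\ \bigcup_{R'}\tau_{R'},\qquad\text{with $\beta$ applicable and }\tau_{R'}\in A(R',\gamma'|_{\partial R'}).
\]

If $\tau\in A(R,\gamma)$, then $\gamma\cup\tau$ satisfies every edge meeting $R$. Indeed, such an edge is either checked in (a) or meets exactly one component $R'$, and in the second case induction applies. Conversely, let $\alpha$ be a solution and let $\cR$ be as in Definition~\ref{def:cat}. For $R\in\cR$, the move in (iii) is applicable to $(R,\alpha|_{\partial R})$, so induction gives $\alpha|_R\in A(R,\alpha|_{\partial R})$. The set of solutions is therefore exactly the product of the sets $A(R,\emptyset)$ over the components $R$ of $V$, where a state missing from $\cF$ gives the empty set.

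For each state in $\cF$, create the gate
\begin{equation}\label{eq:gate}
G(R,\gamma)=\bigvee_{\beta\text{ applicable}}\Bigg(\bigwedge_{\text{output }v\in S\cap R}\langle v,\beta(v)\rangle\ \wedge\ \bigwedge_{R'}G(R',\gamma'|_{\partial R'})\Bigg).
\end{equation}
The output is the conjunction of $G(R,\emptyset)$ over the components of $V$, with a missing gate read as false. The gate $G(R,\gamma)$ mentions $X_{v,a}$ only for $v\in R$, so all conjunctions are decomposable. By induction, it is the disjunction of the encodings of the members of $A(R,\gamma)$, restricted to the output variables. Hence the circuit represents $Q(D)$. It is built in time polynomial in $|\cF|$, $|\cM|$ and $N$.
\end{proof}

\subsection{Unions of conjunctive queries}

\begin{proposition}\label{prop:union}
For every $w\ge2$, unions $Q_1(\bar x)\vee\cdots\vee Q_m(\bar x)$ of CQs of adaptive width at most $w$ admit an FPRAS and an FPAUS.
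\end{proposition}

\begin{proof}
In the terms $\langle v,a\rangle$, replace $\dom(v)$ by the set of all constants of $D$, so that all the $Q_i$ use the same encoding. The disjunction of their circuits is a DNNF circuit representing $\bigcup_iQ_i(D)$.
\end{proof}

%======================================================================
\section{A Polynomial-Size Catalogue for Bounded Adaptive Width}\label{sec:catalogue}

In this section we prove Theorem~\ref{thm:cat}. Since $\adw(H)\le|V|\le N$, we may assume that $w$ is an integer with $2\le w\le N$.

\subsection{Fractional cuts}

\begin{definition}
A \emph{fractional cut} is a pair $(y,p)$. Here $y$ is a weighting whose values are positive multiples of $1/N$, and $p:E\to[0,1]$ satisfies
\[
|p(e)-p(f)|\le y[v]\qquad\text{whenever }v\in e\cap f.
\]
Its two \emph{sides}, which may overlap, are
\begin{align*}
V^-&=\{v: y[v]<1\text{ and }p(e)<1\text{ for all }e\ni v\},\\
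V^+&=\{v: y[v]<1\text{ and }p(e)>0\text{ for all }e\ni v\}.
\end{align*}
\end{definition}

The width of $H$ is used only through the following lemma, which is proved in Section~\ref{sec:cuts}.

\begin{lemma}\label{lem:split}
There is an integer $\kappa=O(w\log w)$, with $\kappa\ge2$ and computable from $w$, for which the following holds. Given a rational weighting $\nu$, one can compute in polynomial time a rational fractional cut with
\[
\|y\|\le\kappa,\qquad \nu[V^-]\le\tfrac89\|\nu\|,\qquad \nu[V^+]\le\tfrac89\|\nu\|.
\]
\end{lemma}

For the rest of this subsection, fix a fractional cut $(y,p)$ with $\|y\|\le\kappa$.

\paragraph{Thresholds.}
The \emph{scale} $\ell_v$ of a vertex $v$ is the integer power of two with $y[v]\le\ell_v<2y[v]$. Thus $1/N\le\ell_v<2\kappa$. Define
\[
b_v=\Big\lfloor \min_{e\ni v}p(e)/\ell_v\Big\rfloor,\qquad
J_v=\big[(b_v-2)\ell_v,\ (b_v+4)\ell_v\big),\qquad
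S(r)=\{v: r\in J_v\}.
\]
We call $S(r)$ the \emph{cut at threshold} $r\in\mathbb{R}$. Every edge $e\ni v$ has $b_v\ell_v\le p(e)<(b_v+2)\ell_v$, and so
\begin{equation}\label{eq:J}
[\,p(e)-2\ell_v,\ p(e)+2\ell_v\,]\ \subseteq\ J_v\ \subseteq\ [\,p(e)-4\ell_v,\ p(e)+4\ell_v\,].
\end{equation}

Fix a linear order $\prec$ on $V$ in which larger scales come first. For $v\in e$, let
\[
e_v=\{u\in e: u\prec v\text{ and }b_u\equiv b_v \!\!\pmod 2\}.
\]
The \emph{context} of $v$ is $\Gamma(v)=\bigcup_{e\ni v}e_v$.

\begin{lemma}\label{lem:geom}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item Let $r\in(0,1)$, and let $C$ be a nonempty connected set disjoint from $S(r)$. Then either $p(e)<r$ for all edges meeting $C$ and $C\subseteq V^-$, or $p(e)>r$ for all edges meeting $C$ and $C\subseteq V^+$. We say that the \emph{sign} of $C$ is $-$ or $+$, respectively.
\item If $v\in S(r)$, then $\Gamma(v)\subseteq S(r)$.
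\item If $C$ is connected and the edges $e,f$ meet $C$, then $|p(e)-p(f)|\le2y[C]$.
\item If $m$ is an integer power of two, then $\{v\in S(r):\ell_v\ge m\}$ depends only on $\lfloor r/m\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $v\in C$. The interval $J_v$ contains $p(e)$ for all $e\ni v$ but does not contain $r$, so these values lie strictly on one side of $r$. Adjacent vertices share an edge, so the side is the same throughout $C$. Also, \eqref{eq:J} gives $2y[v]<|p(e)-r|\le1$.

(b) Let $u\in e_v$. We show that $J_v\subseteq J_u$. If $\ell_u\ge2\ell_v$, this follows from \eqref{eq:J}. Otherwise $\ell_u=\ell_v$. The two minima that define $b_u$ and $b_v$ then lie in $[p(e)-\ell_v,p(e)]$, so $|b_u-b_v|\le1$. The parities agree, so $J_u=J_v$.

(c) Join a vertex of $e$ to a vertex of $f$ by an induced path in $C$. Apply the defining inequality of a fractional cut at each vertex of the path, and then \eqref{eq:path}.

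(d) If $\ell_v\ge m$, both endpoints of the half-open interval $J_v$ are multiples of $m$.
\end{proof}

\paragraph{Predicting a value from its context.}
Let $\beta$ be an assignment defined on $\Gamma(v)$, and let $e\ni v$. Among the members of $T_e$ that agree with $\beta$ on $e_v$, let $\pi_{e,v}(a\mid\beta)$ be the fraction that map $v$ to $a$. It is $0$ if there are no such members. The \emph{predictor} of $v$ is
\[
q_v(a\mid\beta)=\sum_{e\ni v}\frac{y(e)}{y[v]}\,\pi_{e,v}(a\mid\beta).
\]
It depends on $\beta$ only through $\beta|_{\Gamma(v)}$, and $\sum_aq_v(a\mid\beta)\le1$. The \emph{cost} of $v$ under $\beta$ is
\[
c_v(\beta)=-\log q_v(\beta(v)\mid\beta)\ \in\ [0,\infty].
\]

\begin{lemma}\label{lem:kraft}
Let $v_1,\dots,v_n$ be distinct vertices. Suppose that each has a predictor, possibly from a different fractional cut, and that the corresponding context of $v_i$ lies in $\{v_1,\dots,v_{i-1}\}$. For an integer $L\ge0$, at most $2^L$ assignments on $\{v_1,\dots,v_n\}$ have total cost at most $L$. They can be listed in $2^L$ times polynomial time.
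\end{lemma}

\begin{proof}
For each $i$, the products $\prod_{j\le i}q_{v_j}(\beta(v_j)\mid\beta)$ sum to at most $1$ over the assignments $\beta$ on $\{v_1,\dots,v_i\}$. So at most $2^L$ of them are at least $2^{-L}$. The product cannot increase when $\beta$ is extended. We can therefore extend one vertex at a time and discard assignments whose product falls below $2^{-L}$. All the numbers involved are rational.
\end{proof}

\paragraph{The charge of a cut.}
For a solution $\alpha$ and a threshold $r\in(0,1)$, define two weightings:
\[
g(e)=\frac{y(e)}{\max\{|p(e)-r|,\,1/N\}},\qquad
h(e)=g(e)+\sum_{v\in S(r)\,:\,e(v)=e}c_v(\alpha).
\]
We call $h$ the \emph{charge}. Its second term pays for the values on the cut, and $g$ will pay for the threshold. Put $K=84\kappa\log N$.

\begin{lemma}\label{lem:threshold}
For every solution $\alpha$ and every weighting $\Lambda$, there is an $r\in(0,1)$ such that $\|h\|\le K$ and
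\begin{equation}\label{eq:sparse}
\Lambda\big(\{e:|p(e)-r|\le\rho\}\big)\le9\sqrt{\rho}\;\|\Lambda\|\qquad\text{for all }\rho>0.
\end{equation}
\end{lemma}

\begin{proof}
Fix an edge $e$ and a parity. Over the vertices $v\in e$ for which $b_v$ has this parity, the product of the numbers $\pi_{e,v}(\alpha(v)\mid\alpha)$ telescopes. It equals the fraction of $T_e$ that agrees with $\alpha$ on these vertices, which is at least $1/N$. By convexity of $-\log$,
\[
\sum_vy[v]\,c_v(\alpha)\ \le\ \sum_ey(e)\sum_{v\in e}-\log\pi_{e,v}(\alpha(v)\mid\alpha)\ \le\ 2\kappa\log N.
\]
Choose $r$ uniformly in $(0,1)$. Then $\Pr[v\in S(r)]\le6\ell_v\le12y[v]$, so the expected total cost of $S(r)$ is at most $24\kappa\log N$. Also $\mathbb{E}\,g(e)\le(2+2\ln N)\,y(e)\le4y(e)\log N$. Thus $\mathbb{E}\|h\|\le28\kappa\log N=K/3$.

For every $x\in[0,1]$ we have $\int_0^1|x-r|^{-1/2}\,dr\le2\sqrt2<3$. Hence the sum $\sum_e\Lambda(e)\,|p(e)-r|^{-1/2}$ has expectation at most $3\|\Lambda\|$. By Markov's inequality, with probability at least $1/3$ this sum is at most $9\|\Lambda\|$ and also $\|h\|\le K$. The bound on the sum implies \eqref{eq:sparse}.
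\end{proof}

\subsection{A hierarchy that does not depend on the solution}

Let $\lambda=17/16$, and let $d=O(\log N)$ be the least integer with $\lambda^d>18N$. We define a fractional cut $\Phi(\sigma)$ for every word $\sigma\in\{-,+\}^t$ with $0\le t<d$, by induction on $t$.

Given a word $\sigma$ of length $t\le d$ and $1\le s\le t$, its \emph{level-$s$ fractional cut} is $\Phi(\sigma_1\cdots\sigma_{s-1})$. The objects belonging to it carry the index $s$, as in $y_s$, $p_s$, $V_s^\pm$, $S_s(r)$ and $\Gamma_s(v)$. Let $y_0$ be the constant weighting $\kappa/N$. For $0\le s\le t$ define
\[
U_s(\sigma)=\bigcap_{s<j\le t}V_j^{\sigma_j},\qquad\text{and let}\qquad
\nu_\sigma=\sum_{s=0}^t\lambda^{t-s}\;y_s|U_s(\sigma).
\]
An empty intersection is $V$. For $t<d$, let $\Phi(\sigma)$ be the result of applying Lemma~\ref{lem:split} to $\nu_\sigma$.

\begin{lemma}\label{lem:hier}
The hierarchy can be computed in time $N^{O(1)}$. For every $\sigma$ of length $t\le d$ and every $0\le s\le t$,
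\[
y_s[U_s(\sigma)]\le18\kappa\,\lambda^{-(t-s)}.
\]
If $t=d$, then $U_0(\sigma)=\emptyset$.
\end{lemma}

\begin{proof}
There are $N^{O(1)}$ words. Each $y_s$ takes values that are multiples of $1/N$ and at most $\kappa$, so every $\nu_\sigma$ has bit length $N^{O(1)}$. This gives the running time.

We claim that $\|\nu_\sigma\|\le18\kappa$. For the empty word the norm is at most $\kappa$. Let $V^\pm$ be the sides of $\Phi(\sigma)$. An edge that meets $U_s(\sigma)\cap V^\pm$ meets both sets, and the new level adds weight at most $\kappa$. Hence
\[
\|\nu_{\sigma\pm}\|\ \le\ \kappa+\lambda\,\nu_\sigma[V^\pm]\ \le\ \kappa+\tfrac{17}{16}\cdot\tfrac89\cdot18\kappa\ =\ 18\kappa.
\]
The stated inequality follows by keeping only the term with index $s$. If $U_0(\sigma)$ is nonempty, the case $s=0$ gives $\kappa/N\le18\kappa\lambda^{-t}$, so $t<d$.
\end{proof}

\subsection{The decomposition followed by a solution}

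Fix a solution $\alpha$. We define a forest of \emph{positions}. This forest is used only in the analysis.

A position of depth $t$ consists of a word $\sigma\in\{-,+\}^t$, thresholds $r_1,\dots,r_t\in(0,1)$ and a \emph{region} $R$. We write $S_s=S_s(r_s)$, and we write $g_s,h_s$ for the weightings of level $s$ at $\alpha$ and $r_s$. The region is a component of $V\setminus(S_1\cup\dots\cup S_t)$, and $\sigma_s$ is its sign with respect to $S_s$. For $0\le s\le t$ put
\[
C_s=\text{the component of }V\setminus(S_{s+1}\cup\dots\cup S_t)\text{ that contains }R.
\]
Thus $R=C_0\subseteq C_1\subseteq\dots\subseteq C_t$, and $C_{s-1}$ is the component of $C_s\setminus S_s$ containing $R$. A level $s\ge1$ is \emph{active} if $S_s$ meets $C_s$. The \emph{load} of the position is the weighting
\[
\Lambda=\sum_{s\text{ active}}h_s|C_s .
\]

The positions of depth $0$ have the components of $V$ as their regions. At a position of depth $t<d$, choose $r_{t+1}$ by applying Lemma~\ref{lem:threshold} to $\Phi(\sigma)$, $\alpha$ and the load $\Lambda$. The position then has one child for each component $R'$ of $R\setminus S_{t+1}$. The child has region $R'$, and it appends $r_{t+1}$ to the thresholds and the sign of $R'$ to $\sigma$.

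For $j>s$, the set $C_s$ is connected, avoids $S_j$ and contains $R$. It therefore has sign $\sigma_j$ with respect to $S_j$. So $C_s\subseteq U_s(\sigma)$, and Lemma~\ref{lem:hier} gives
\begin{equation}\label{eq:decay}
y_s[C_s]\le18\kappa\,\lambda^{-(t-s)}.
\end{equation}
Since $R\subseteq U_0(\sigma)$, it also shows that there is no position of depth $d$.

Define $\theta(i)=9\sqrt{180\kappa\lambda^{-i}}$. Let $i_0$ be the least nonnegative integer with $\theta(i_0)\le1/2$, and put $L=2(i_0+1)K$. Let $i_1$ be the least nonnegative integer with $\theta(i_1)L<1/8$, and put $k=i_1+1$. These numbers do not depend on $\alpha$, and
\begin{equation}\label{eq:params}
L=O(\kappa\log\kappa\,\log N),\qquad k=O(\log\kappa+\log\log N).
\end{equation}

\begin{lemma}\label{lem:load}
Every position has $\|\Lambda\|\le L$ and at most $k$ active levels.
\end{lemma}

\begin{proof}
We use induction on the depth $t$. The case $t=0$ is trivial. We first show that every active level $s$ satisfies
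\begin{equation}\label{eq:older}
\sum_{j<s,\ j\text{ active}}h_j[C_j]\ \le\ \theta(t-s)\,L.
\end{equation}
Take $v\in S_s\cap C_s$. By \eqref{eq:J}, we have $|p_s(e(v))-r_s|\le8y_s[v]$. By Lemma~\ref{lem:geom}(c) and \eqref{eq:decay}, every edge $f$ meeting $C_s$ then satisfies
\begin{equation}\label{eq:near}
|p_s(f)-r_s|\ \le\ 2y_s[C_s]+8y_s[v]\ \le\ 180\kappa\,\lambda^{-(t-s)}.
\end{equation}
Consider the ancestor of depth $s-1$, where $r_s$ was chosen. Let $C'_j$ be its sets and $\Lambda'$ its load. For $j<s$ we have $C_j\subseteq C'_j$, because more cuts have been removed since then. So a level $j<s$ that is active now was active at the ancestor, and $h_j|C_j\le h_j|C'_j$ on every edge. Moreover $C_j\subseteq C_s$. The left side of \eqref{eq:older} is therefore at most $\Lambda'[C_s]$. By \eqref{eq:near} and the property \eqref{eq:sparse} of $r_s$, this is at most $\theta(t-s)\|\Lambda'\|$. By induction $\|\Lambda'\|\le L$, which proves \eqref{eq:older}.

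Each level contributes at most $K$ to $\|\Lambda\|$. If no active level has $t-s\ge i_0$, then $\|\Lambda\|\le i_0K\le L$. Otherwise, let $s$ be the largest such level. By \eqref{eq:older}, the levels below $s$ contribute at most $L/2$. There are at most $i_0+1$ other active levels, and they contribute at most $(i_0+1)K=L/2$.

It remains to count the active levels. Let $j$ be active, and take $v\in S_j\cap C_j$. Every edge $e\ni v$ has $\max\{|p_j(e)-r_j|,1/N\}\le8y_j[v]$. Hence $h_j[C_j]\ge g_j[v]\ge1/8$. By \eqref{eq:older}, an active level $s$ with $t-s\ge i_1$ has no active level below it. So there is at most one such level, and there are at most $i_1$ levels with $t-s<i_1$.
\end{proof}

\subsection{Listing the states}

A \emph{description} consists of the following data:
\begin{itemize}
\item a word $\sigma$ of some length $t<d$, a vertex $u$, and a set $\cA\subseteq\{1,\dots,t\}$ with $|\cA|\le k$;
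\item for each $s\in\cA$, an integer power of two $m_s\in[1/N,2\kappa]$ and an integer $a_s$, such that $\prod_{s\in\cA}(|a_s|+3)\le2^{3k+5L}$.
\end{itemize}
To decode a description, put $\hat S_s=\emptyset$ for $s\notin\cA$. For $s\in\cA$ put
\[
\hat r_s=m_s\big(\lfloor p_s(e(u))/m_s\rfloor+a_s\big),\qquad
\hat S_s=\{v\in S_s(\hat r_s): v\text{ has level-$s$ scale at least }m_s\}.
\]
Discard the description if $u$ lies in some $\hat S_s$. Otherwise, let $\hat C_t$ be the component of $V$ containing $u$, and for $s=t,\dots,1$ define
\[
B_s=\hat S_s\cap\hat C_s,\qquad \hat C_{s-1}=\text{the component of }\hat C_s\setminus B_s\text{ containing }u.
\]
The sets $B_s\subseteq\hat C_s\setminus\hat C_{s-1}$ are pairwise disjoint. Let $B$ be their union, and give each $v\in B_s$ its level-$s$ predictor. Order $B$ as $B_t,B_{t-1},\dots,B_1$, using the level-$s$ order $\prec$ inside $B_s$.

\begin{lemma}\label{lem:closed}
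We have $\partial\hat C_0\subseteq B$, and the context of every vertex of $B$ consists of earlier vertices of $B$.
\end{lemma}

\begin{proof}
We have $\partial\hat C_t=\emptyset$ and $\partial\hat C_{s-1}\subseteq B_s\cup\partial\hat C_s$. Hence $\partial\hat C_s\subseteq\bigcup_{j>s}B_j$ for every $s\ge 0$.

Let $v\in B_s$ and $v'\in\Gamma_s(v)$. At level $s$ we have $v'\prec v$, so the scale of $v'$ is at least that of $v$. Lemma~\ref{lem:geom}(b) then gives $v'\in\hat S_s$. If $v'\in\hat C_s$, it lies in $B_s$ and precedes $v$. Otherwise $v'\in\partial\hat C_s$, since it is adjacent to $v$, and so it lies in some $B_j$ with $j>s$.
\end{proof}

\paragraph{The algorithm.}
The catalogue is computed as follows.
\begin{center}
\fbox{\parbox{0.94\textwidth}{
\textbf{Algorithm} \textsc{Catalogue}
\begin{enumerate}
\item Compute the hierarchy $\Phi$, and set $\cF=\cM=\emptyset$.
\item For each fractional cut in the hierarchy and each $r\in\{0,1/N,\dots,1\}$, add to $\cM$ all assignments on $S(r)$ of total cost at most $K$.
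\item For each description that is not discarded, list all assignments $\beta$ on $B$ of total cost at most $L$, and add the states $(\hat C_0,\beta|_{\partial\hat C_0})$ to $\cF$.
\end{enumerate}
}}
\end{center}
Both listings use Lemma~\ref{lem:kraft}. Its hypothesis holds in step 2 by Lemma~\ref{lem:geom}(b), and in step 3 by Lemma~\ref{lem:closed}.

\begin{lemma}\label{lem:found}
If $R$ is the region of a position of a solution $\alpha$, then $(R,\alpha|_{\partial R})\in\cF$.
\end{lemma}

\begin{proof}
Take the word $\sigma$ of the position, any $u\in R$, and the set $\cA$ of active levels. Lemma~\ref{lem:load} gives $|\cA|\le k$.

Let $s$ be active. The connected set $C_s$ strictly contains $C_{s-1}$, so $Y_s=\partial C_{s-1}\cap C_s$ is a nonempty subset of $S_s$. Let $m_s$ be the smallest level-$s$ scale of a vertex of $Y_s$, and put
\[
a_s=\lfloor r_s/m_s\rfloor-\lfloor p_s(e(u))/m_s\rfloor .
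\]
By Lemma~\ref{lem:geom}(d), $\hat S_s$ consists of the vertices of $S_s$ of scale at least $m_s$. Thus $Y_s\subseteq\hat S_s\subseteq S_s$. In particular $u\notin\hat S_s$, and the component of $C_s\setminus\hat S_s$ containing $u$ is $C_{s-1}$. For an inactive level we have $C_{s-1}=C_s$ and $\hat S_s=\emptyset$. Downward induction gives $\hat C_s=C_s$ for all $s$, so $\hat C_0=R$.

We now bound $a_s$. Take $v\in Y_s$ of scale $m_s$, and an induced path $u=v_1,\dots,v_n$ in $C_{s-1}$ such that $v_n$ is adjacent to $v$. Let $f_0=e(u)$. For $1\le i<n$ let $f_i$ be an edge containing $v_i$ and $v_{i+1}$, and let $f_n$ be an edge containing $v_n$ and $v$. Put $\Delta_i=|p_s(f_i)-r_s|$. Since $v\in S_s$, \eqref{eq:J} gives $\Delta_n\le4m_s$.

Let $1\le i\le n$. Since $v_i\notin S_s$, \eqref{eq:J} shows that every edge $e\ni v_i$ has $|p_s(e)-r_s|>2y_s[v_i]\ge2/N$. In particular $\Delta_i>2y_s[v_i]$. So every $e\ni v_i$ satisfies
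\[
\max\{|p_s(e)-r_s|,1/N\}=|p_s(e)-r_s|\le\Delta_i+y_s[v_i]\le\tfrac32\Delta_i ,
\]
and hence $y_s[v_i]/\Delta_i\le\frac32g_s[v_i]$. Both $f_{i-1}$ and $f_i$ contain $v_i$, so
\[
\ln\frac{\Delta_{i-1}}{\Delta_i}\ \le\ \frac{\Delta_{i-1}-\Delta_i}{\Delta_i}\ \le\ \frac{y_s[v_i]}{\Delta_i}\ \le\ \tfrac32\,g_s[v_i].
\]
Summing over $i$ and using \eqref{eq:path}, we get $\ln(\Delta_0/\Delta_n)\le3g_s[C_s]\le3h_s[C_s]$. Therefore
\[
|a_s|+3\ \le\ \Delta_0/m_s+4\ \le\ 8\exp(3h_s[C_s]).
\]
The product of these bounds over $\cA$ is at most $8^k\exp(3\|\Lambda\|)\le2^{3k+5L}$, by Lemma~\ref{lem:load}. Our data thus form a description, and it is not discarded.

Finally, $B_s\subseteq S_s\cap C_s$, and the home of each vertex of $B_s$ meets $C_s$. So the total cost of $\alpha|_B$ is at most $\sum_{s\in\cA}h_s[C_s]=\|\Lambda\|\le L$. Step 3 therefore lists $\alpha|_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
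Let $\alpha$ be a solution, and let $\cR$ be the family of regions of its positions. Condition (i) of Definition~\ref{def:cat} holds by construction, and (ii) is Lemma~\ref{lem:found}.

For (iii), let $R\in\cR$, and take a position with region $R$ whose depth $t$ is as large as possible. Then $t<d$. The cut $S=S_{t+1}$ chosen there meets $R$, since otherwise a child would have region $R$. The components of $R\setminus S$ are the regions of the children. The cost of $\alpha|_S$ is at most $\|h_{t+1}\|\le K$. All scales are at least $1/N$, so by Lemma~\ref{lem:geom}(d) the set $S$ is one of the cuts considered in step 2. Hence $\alpha|_S\in\cM$.

It remains to bound the running time. Step 1 takes time $N^{O(1)}$, and step 2 takes time $2^KN^{O(1)}$. In a description there are $N^{O(1)}$ choices for $\sigma$, $u$ and $\cA$. Since $\log\kappa=O(\log N)$, the number of choices for the $m_s$ is at most
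\[
(\log(4\kappa N))^k=2^{O((\log\kappa+\log\log N)\log\log N)}=N^{O(\log\kappa)} .
\]
Because $\sum_{a\in\mathbb{Z}}(|a|+3)^{-2}<1$, at most $M^2$ integer sequences of a given length satisfy $\prod(|a_s|+3)\le M$. So there are at most $2^{6k+10L}$ choices for the $a_s$. The same bound applies to their prefixes, so they can be generated one entry at a time. Each description is processed in time $2^LN^{O(1)}$. By \eqref{eq:params}, the total time is $N^{O(\kappa\log\kappa)}=N^{O(w\log^2w)}$.
\end{proof}

%======================================================================
\section{Computing Fractional Cuts via Region Growing}\label{sec:cuts}

We now prove Lemma~\ref{lem:split}. If $\nu=0$, take $y\equiv1/N$ and $p\equiv0$. Otherwise, normalize so that $\|\nu\|=1$.

Given a weighting $z$, the \emph{length} of a path is the sum of $z[v]$ over all its vertices, endpoints included. Let $\len(u,f)$ be the least length of a path from the vertex $u$ to a vertex of the edge $f$, or $\infty$ if there is no such path. The next lemma is a variant of Lanzinger's bound \cite{Lan26} on the linear program of \cite{KLSSX24}.

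\begin{lemma}\label{lem:lp}
One can compute in polynomial time a rational weighting $z$ with $\|z\|\le w$ such that $\nu(\{f:\len(u,f)\le1/4\})\le2/3$ for every vertex $u$.
\end{lemma}

\begin{proof}
Call $S\subseteq V$ \emph{balanced} if every component $C$ of $V\setminus S$ has $\nu[C]\le1/2$. Every tree decomposition has a balanced bag. To see this, assign each edge to a node whose bag contains it. Choose a node $x$ whose removal leaves only subtrees of assigned weight at most $1/2$, and let $S$ be its bag. For a component $C$ of $V\setminus S$, the nodes whose bags meet $C$ form a connected set avoiding $x$, and every edge meeting $C$ is assigned to one of them.

Thus, for every fractional independent set $\mu$, some balanced $S$ has $\sum_{v\in S}\mu(v)\le w$. The fractional independent sets form a compact convex polytope. By the minimax theorem, there is a random balanced set $S$ with $\sum_v\mu(v)\Pr[v\in S]\le w$ for all $\mu$. By linear programming duality, some weighting $z$ has $\|z\|\le w$ and $z[v]\ge\Pr[v\in S]$ for all $v$.

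Fix $u$. For each outcome of $S$, the edges $f$ such that every path from $u$ to $f$ meets $S$ have total $\nu$-weight at least $1/2$. For a given $f$, this event has probability at most $\min\{1,\len(u,f)\}$. Hence
\begin{equation}\label{eq:spread}
\sum_f\nu(f)\min\{1,\len(u,f)\}\ge\tfrac12\qquad\text{for every }u.
\end{equation}

To find such a $z$, solve the linear program in the variables $z(e)\ge0$ and $x_{u,f}\in[0,1]$ with the constraints
\begin{gather*}
\|z\|\le w,\qquad \sum_f\nu(f)\,x_{u,f}\ge\tfrac12\quad(u\in V),\\
x_{u,f}\le z[u]\quad(u\in f),\qquad x_{u,f}\le z[u]+x_{u',f}\quad(u,u'\text{ adjacent}).
\end{gather*}
It is feasible, with $x_{u,f}=\min\{1,\len(u,f)\}$ for the weighting above. Every feasible point has $x_{u,f}\le\min\{1,\len(u,f)\}$ for its own weighting $z$, and so satisfies \eqref{eq:spread}. Finally, if the edges with $\len(u,f)\le1/4$ have weight $\xi$, then \eqref{eq:spread} gives $\xi/4+(1-\xi)\ge1/2$. Thus $\xi\le2/3$.
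\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $b$ be the least positive integer with $b\ge4(5+\lceil\log(6wb)\rceil)$. Then $b=O(\log w)$. Put
\[
\eta=1/b,\qquad j^*=\lceil\log(6wb)\rceil,\qquad\kappa=wb+1,
\]
so that $(5+j^*)\eta\le1/4$. Take $z$ from Lemma~\ref{lem:lp}, and let $Z=\{v:z[v]\ge\eta\}$. Note that an edge meets at most one component of $V\setminus Z$. We will construct $p:E\to[0,1]$ with two properties:
\begin{enumerate}[label=(\roman*)]
\item $|p(e)-p(f)|\le z[v]/\eta$ whenever $v\in(e\cap f)\setminus Z$;
\item $\nu[W^-]\le8/9$ and $\nu[W^+]\le8/9$, where $W^-$ is the set of $v\notin Z$ with $p(e)<1$ for all $e\ni v$, and $W^+$ is the set of $v\notin Z$ with $p(e)>0$ for all $e\ni v$.
\end{enumerate}
This suffices. Put $y(e)=(\lfloor Nz(e)/\eta\rfloor+1)/N$. Then $y\ge z/\eta$ and $\|y\|\le wb+1=\kappa$. Vertices of $Z$ have $y[v]\ge1$, so $(y,p)$ is a fractional cut and $V^\pm\subseteq W^\pm$.

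\lead{Case 1: every component $C$ of $V\setminus Z$ has $\nu[C]\le2/3$.}
Select components one at a time, until the set $A$ of edges meeting a selected component has $\nu(A)\ge1/9$ or no component remains. Then $\nu(A)\le7/9$. Let $p$ be $0$ on $A$ and $1$ elsewhere. It is constant on the edges containing any given $v\notin Z$, so (i) holds. Edges meeting $W^-$ lie in $A$, and edges meeting $W^+$ lie outside $A$. Either $\nu(A)\ge1/9$ or $W^+=\emptyset$, so (ii) holds.

\lead{Case 2: some component $C$ of $V\setminus Z$ has $\nu[C]>2/3$.}
Let $E'$ be the set of edges meeting $C$. For distinct $e,f\in E'$, let $\dist(e,f)$ be the least length of a path in $C$ from a vertex of $e$ to a vertex of $f$, and put $\dist(e,e)=0$. This is a pseudometric on $E'$. Write $\Ball(e,\rho)$ for its closed balls. For $u\in e\cap C$ we have $\len(u,f)\le\eta+\dist(e,f)$. Lemma~\ref{lem:lp} therefore gives
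\begin{equation}\label{eq:light}
\nu\big(\Ball(e,(4+j^*)\eta)\big)\le2/3\qquad\text{for all }e\in E'.
\end{equation}

We first cover $E'$ by few small balls. Let $e\in E'$. Since $\nu(E')>2/3$, \eqref{eq:light} gives an edge $f\in E'$ with $\dist(e,f)>\eta$. Among the shortest paths from $e$ to $f$, take one with the fewest vertices. It is induced. Its first initial segment of length at least $\eta$ has length less than $2\eta$, because $C$ avoids $Z$. All edges meeting this segment lie in $\Ball(e,2\eta)$, so \eqref{eq:path} gives $z(\Ball(e,2\eta))\ge\eta/2$. Greedily choose a maximal set of \emph{centers} in $E'$ at pairwise distance greater than $4\eta$. Their balls of radius $2\eta$ are disjoint, so there are at most $2wb$ centers. Their balls of radius $4\eta$ cover $E'$.

Next we grow a set $A\subseteq E'$, starting from $A=\emptyset$. Let $\bar A$ be the set of edges of $E'$ within distance $\eta$ of $A$. We maintain $\nu(\bar A)\le2\nu(A)$. While $\nu(A)<1/9$, do the following. The set $F=E'\setminus\bar A$ has weight greater than $2/3-2/9>1/3$. So for some center $c$, the sets
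\[
F_j=F\cap\Ball(c,(4+j)\eta)\qquad(0\le j\le j^*)
\]
satisfy $\nu(F_0)>1/(6wb)\ge2^{-j^*}$. Since $\nu(F_{j^*})\le1$, some $j<j^*$ has $\nu(F_{j+1})\le2\nu(F_j)$. Add $F_j$ to $A$. The set $F_j$ is nonempty and was disjoint from $A$, and $\bar A$ grows by a subset of $F_{j+1}$. Hence the invariant is preserved, and there are at most $N$ rounds.

At the end, $\nu(A)\ge1/9$. Before the last round we had $\nu(\bar A)<2/9$, and by \eqref{eq:light} that round added at most $2/3$. So $\nu(\bar A)\le8/9$. Define
\[
p(e)=\min\{1,\dist(e,A)/\eta\}\quad\text{for }e\in E',\qquad p(e)=1\quad\text{for }e\notin E'.
\]
If $v\in e\cap f\cap C$, then $\dist(e,f)\le z[v]$. If $v\notin Z\cup C$, then no edge containing $v$ is in $E'$. This proves (i). Edges meeting $W^-$ lie in $\bar A$, and edges meeting $W^+$ lie outside $A$. This proves (ii). All steps take polynomial time.
\end{proof}

%======================================================================
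\section{Other Applications of the Compilation Theorem}\label{sec:apps}

\subsection{Constraint satisfaction problems}

An instance of the constraint satisfaction problem (CSP) with explicitly listed relations is a hypergraph with a table for each edge. It is therefore a CQ together with a database, and a set of distinguished variables plays the role of the output variables.

\begin{theorem}
On every class of hypergraphs of bounded submodular width, CSP is solvable in deterministic polynomial time. The projections of the solutions onto any given set of variables admit an FPRAS and an FPAUS, and they can be listed with polynomial delay.
\end{theorem}

\begin{proof}
Only the listing is not contained in Theorem~\ref{thm:main}. Build the circuit of Theorem~\ref{thm:compile}, and branch on its Boolean variables in a fixed order. Enter a branch only if the restricted circuit, which is again a DNNF circuit, is satisfiable.
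\end{proof}

Together with the hardness theorem of \cite{Lan26}, this shows that fixed-parameter tractability and polynomial-time solvability of CSP coincide on every recursively enumerable class of hypergraphs, assuming $\mathrm{FPT}\ne\mathrm{W}[1]$.

\subsection{Knowledge compilation}

A \emph{join query} is a CQ without constants in which all variables are output variables. A $\{\cup,\times\}$-circuit builds a set of assignments from inputs $v\mapsto a$, using unions of sets over the same variables and products of sets over disjoint variables. Berkholz and Vinall-Smeeth \cite{BV25} proved that there is a constant $c>0$ with the following property. For every join query $Q$ there are arbitrarily large databases $D$ such that every $\{\cup,\times\}$-circuit for $Q(D)$ has size at least $|D|^{c\,\subw(Q)^{1/4}}$, where $|D|$ is the number of facts.

\begin{theorem}
A class of join queries has $\{\cup,\times\}$-circuits for all nonempty results $Q(D)$ of size polynomial in $\|Q\|+\|D\|$ if, and only if, it has bounded submodular width.
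\end{theorem}

\begin{proof}
Necessity follows from the lower bound just stated. For sufficiency, take the circuit \eqref{eq:gate} and delete the unsatisfiable gates. Replace $\langle v,a\rangle$ by $v\mapsto a$, conjunctions by products, and disjunctions by unions. The gate of a state $(R,\gamma)$ then computes $A(R,\gamma)$, which is a set of assignments on exactly the variables $R$.
\end{proof}

\subsection{Probabilistic databases}

In a \emph{tuple-independent database}, each fact is present independently with a given rational probability. A CQ is \emph{self-join-free} if its atoms use distinct relation symbols.

\begin{theorem}
For every $w\ge2$, there is an FPRAS for the probability that a given self-join-free CQ $Q$ with $\adw(Q)\le w$ has an answer in a given tuple-independent database.
\end{theorem}

\begin{proof}
Let $D$ consist of the facts of positive probability, and take one Boolean variable per fact. An atom without variables contributes an independent factor, so assume that there are none. In \eqref{eq:gate}, replace the terms $\langle v,\beta(v)\rangle$ by the variables of the facts to which $\gamma'$ maps the atoms checked in condition (a). Each edge meeting $R$ is either checked there or meets exactly one component $R'$. Distinct atoms use disjoint sets of facts, so the circuit is decomposable. It has no negations. Since the catalogue covers every solution, the circuit accepts a subset of $D$ exactly when $Q$ has an answer in that subset.

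Round each probability down to a number $a/2^b$, with $b$ polynomial, losing a factor of at most $1-\eps/(3|E|)$. The rounded database is obtained from the original one by deleting each present fact independently with probability at most $\eps/(3|E|)$. A solution uses $|E|$ facts, so the probability of having an answer drops by a factor of at most $1-\eps/3$. Now replace the variable of each fact by a DNF formula over $b$ fresh bits, with at most $b$ terms, stating that they encode a number less than $a$. The result is a DNNF circuit whose fraction of satisfying assignments is the rounded probability. Apply Theorem~\ref{thm:dnnf} with error $\eps/3$.
\end{proof}

%======================================================================
\end{document}
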